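\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\RSA}{\mbox{\sc RSA}}
\newcommand{\DMCD}{\mbox{\sc DMCD}}
\newcommand{\opt}{\mbox{\sc opt}}
\newcommand{\Cluster}{\mbox{\sc Cluster}}
\newcommand{\Guide}{\mbox{\sc Guide}}
\newcommand{\Chain}{\mbox{\sc Chain}}
\newcommand{\Fetch}{\mbox{\sc Fetch}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Sharp competitive ratios for the Rectilinear Steiner Arborescence problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

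\begin{abstract}
Kantor and Kutten proved that the deterministic competitive ratio of the {\em Rectilinear Steiner Arborescence} problem ($\RSA$) in the plane is $\Theta(\frac{\log N}{\log\log N})$, where $N$ is the number of terminals. We determine the ratio up to a factor $1+o(1)$, in every fixed dimension, for both deterministic and randomized algorithms. It is $(1+o(1))\frac{\ln N}{\ln\ln N}$ in the plane and $(2+o(1))\frac{\ln N}{\ln\ln N}$ in every dimension $d\ge3$. If terminals may arrive in an arbitrary order, the constant is $2$ already in the plane. The constant $1$ also holds for content distribution on a directed line, in terms of the smaller of $N$ and the network size. A simpler use of the same idea gives an $O(\frac{\log N}{\log\log N})$-competitive algorithm for undirected Euclidean Steiner trees in fixed dimension, which matches the lower bound of Alon and Azar.
\end{abstract}

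\paragraph*{Keywords: Online Algorithm, Randomized Algorithm, Steiner Arborescence, Content Distribution}

\section{Introduction}

A Steiner arborescence joins a root to a set of terminals by paths directed away from the root. When one coordinate represents time, it records how a resource is stored and passed on. An online algorithm must then decide where to keep copies before it knows where they will be needed. We determine the asymptotic price of this uncertainty in the rectilinear setting.

\paragraph*{The {\em RSA} problem.}
Fix $d\ge2$. The input consists of {\em requests} $p_1,\dots,p_N\in\R_+^d$. A solution is a finite union of axis-parallel segments that contains, for every request, a path from the origin along which no coordinate decreases. Its cost is its total length, and $\opt$ denotes the minimum cost. The classical case is $d=2$ \cite{RSHS}.

\paragraph*{The {\em online} version of {\em RSA}.}
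We use the model of Berman and Coulston \cite{BC}, with the last coordinate as {\em time}. Requests arrive in nondecreasing order of time, and each must be connected before the next is revealed. Segments are never removed, and those added for $p_i$ must lie at times no earlier than the time of $p_{i-1}$. In {\em unordered} $\RSA$, the requests arrive in any order and segments may be added anywhere.

The discrete counterpart of planar $\RSA$ is {\em Directed Multimedia Content Distribution} ($\DMCD$) \cite{PRR,CHM,KK15}. The network is a directed line with nodes $0,\dots,n-1$, time is integral, and node $0$ initially holds a copy of a file. Moving a copy one node to the right costs $1$, as does storing a copy for one time unit. The algorithm chooses what to store from time $t$ to time $t+1$ before it sees the requests of time $t+1$.

The competitive ratio of an algorithm is the supremum, over fixed sequences of at most $N$ requests, of its expected cost divided by $\opt$.

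\paragraph*{Related work.}
For planar $\RSA$, Berman and Coulston \cite{BC} proved the bounds $O(\log N)$ and $\Omega(\sqrt{\log N})$. Charikar, Halperin and Motwani \cite{CHM} obtained similar bounds for content distribution. Kantor and Kutten \cite{KK15} showed that the deterministic ratio is $\Theta(\frac{\log N}{\log\log N})$, and proved the corresponding result for $\DMCD$. They had earlier given an optimal deterministic $O(\sqrt{\log N})$-competitive algorithm for the symmetric problem, in which paths may also move left \cite{KK14}. We know of no later improvement of \cite{KK15}, and of no earlier bounds for $d\ge3$.

For undirected online Steiner trees, the ratio in general metric spaces is $\Theta(\log N)$ \cite{IW}. Alon and Azar \cite{AA} proved a lower bound of $\Omega(\frac{\log N}{\log\log N})$ in the Euclidean plane. Angelopoulos \cite{Ang} matched it for instances whose optimal tree has a restricted structure. To our knowledge, the best upper bound for general planar instances has remained $O(\log N)$.

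\paragraph*{Our contributions.}
Put
\[
\lambda(N)=\frac{\ln N}{\ln\ln N},\qquad \gamma(N)=\frac{\ln\ln\ln N}{\ln\ln N},\qquad c_2=1,\qquad c_d=2\quad(d\ge3).
\]

\begin{theorem}\label{thm:main}
Fix $d\ge2$. The optimal competitive ratio, deterministic or randomized, is
\begin{enumerate}
\item[(a)] $(c_d\pm O(\gamma(N)))\,\lambda(N)$ for online $\RSA$ in $\R^d$;
\item[(b)] $(2\pm O(\gamma(N)))\,\lambda(N)$ for unordered $\RSA$ in $\R^d$;
\item[(c)] $(1\pm O(\gamma(\nu)))\,\lambda(\nu)$ for $\DMCD$, where $\nu=\min\{n,N\}$.
\end{enumerate}
The upper bounds are attained by deterministic algorithms that do not know $N$. The lower bounds hold for randomized algorithms that do know $N$.
\end{theorem}

Thus randomization does not change even the leading constant, and the separation of $\RSA$ from the symmetric problem persists for randomized algorithms. We also close the gap left by \cite{AA} for undirected trees, up to a constant factor (Theorem~\ref{thm:undirected}).

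\paragraph*{On the relation between this paper and earlier work.}
From \cite{KK15} we take the idea of storing copies at widely separated scales. Our planar lower bound is a randomized and rescaled form of the diagonal construction given there. Charging requests to disjoint regions below them goes back to \cite{CHM} and is also central in \cite{KK15}. The algorithm of \cite{KK15} simulates an auxiliary algorithm that may draw in the past, and both stages lose constant factors. Our planar algorithm is direct: the cost of its own delivery determines what it stores.

In higher dimensions we use the principle behind the traveling salesman theorem of Jones \cite{Jones}, that a short connected set is nearly straight at most locations and scales. For arborescences we prove the form that we need. The lower bound for $d\ge3$ perturbs a curve at successively finer scales, as in \cite{AA}.

\paragraph*{Paper structure.}
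Section~\ref{sec:prelim} defines a restricted problem with a bounded range of scales. Section~\ref{sec:cluster} solves it in the plane, and Section~\ref{sec:guide} solves it in every dimension. Section~\ref{sec:chain} removes the restriction. The lower bounds are in Section~\ref{sec:lower}. Section~\ref{sec:undirected} treats undirected trees.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{General definitions and notation.}
We write a point as $(x,t)$, with {\em position} $x\in\R^{d-1}$ and time $t$. Inequalities between vectors, absolute values $|z|$ and positive parts $z^+$ are taken coordinatewise, and $\one$ is the all-ones vector. Until Section~\ref{sec:undirected}, distances are in the $L_1$ norm $\|\cdot\|$ unless stated otherwise. Hidden constants depend only on $d$. For a power of two $s$, an {\em $s$-cell} is a product of $d$ intervals of the form $[is,(i+1)s)$, $i\in\mathbb Z$.

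A {\em copy} is a point of the solution that is reachable from the origin. To {\em deliver} a copy from $(y,t)$ to $(x,t)$, where $y\le x$, costs $\|x-y\|$. To {\em keep} a copy at a position costs $1$ per time unit. On a request of time $t$, our algorithms plan segments at times $\ge t$, and these are drawn as time advances. A copy is always kept at position $0$. This {\em time axis} costs at most $\opt$ in total, so we treat it as free.

Let $T$ be an optimal solution. By retaining one incoming edge at each vertex, we may assume that $T$ is a tree directed away from the origin.

\begin{observation}\label{obs:box}
If $p$ is a request and $s\le\|p\|$, then $T$ has length at least $s$ in the box $[p-s\one,p]$. Consequently, only $O(\opt/s+1)$ of the $s$-cells contain requests.
\end{observation}
\begin{proof}
The last $s$ units of the path to $p$ lie in the box. For the second claim choose one request in each such cell. All but $O(1)$ of them have norm at least $s$, and each point lies in $O(1)$ of their boxes.
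\end{proof}

\paragraph*{The band problem.}
Let $B_0$ be a sufficiently large constant. Let $B\ge B_0$ be an integer, $\eta$ a power of two, and $\Lambda=2^B\eta$. In the {\em $(\eta,\Lambda)$-band problem}, every request $(x,t)$ arrives together with a free copy at a {\em supply point} $(y,t)$ that satisfies
\begin{equation}\label{eq:supply}
x-2\Lambda\one\ \le\ y\ \le\ (x-\tfrac{\Lambda}{2}\one)^+ .
\end{equation}
An algorithm for this problem is {\em $c$-efficient} if its cost on $m$ requests is $O(mB\Lambda)$ and is also at most
\begin{equation}\label{eq:efficient}
\Big(c+O\Big(\frac{\ln\ln B}{\ln B}\Big)\Big)\frac{B\ln2}{\ln B}\cdot\opt+O(m\eta).
\end{equation}
Here $\opt$ is the ordinary optimum, without supply points. The cost includes the segments planned beyond the last request.

\section{Algorithm $\Cluster$, for the plane}\label{sec:cluster}

Let $d=2$. Set $\theta=1/\ln B$, $\delta=B/\ln^3B$ and $K=\lceil\log_\delta(\Lambda/\eta)\rceil$. The {\em scales} are $s_k=\Lambda\delta^{-k}$ for $0\le k\le K$. On a request $p=(x,t)$, Algorithm $\Cluster$ performs (C1), and then performs (C2) and (C3) for each scale $s<x$.

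\begin{itemize}
\item[(C1)] Among the time axis, the supply point and the copies being kept, take the nearest copy at a position $\le x$, and deliver from it to $p$. Let $D\le2\Lambda$ be its distance, and put $b=\theta D/(4\delta)$. The {\em base} of $p$ is $[x-b,x]\times\{t\}$, and the {\em box} of $p$ is $[x-b,x]\times[t-b,t]$.

\item[(C2)] If the center of some $s$-cluster is within $L_\infty$ distance $s$ of $p$, then $p$ joins one such cluster. Otherwise $p$ becomes the center and first member of a new $s$-cluster. The request {\em proposes} the position $x-\min\{b,s\}$ to its cluster. An $s$-cluster whose center has time $t_0$ keeps a single copy until time $t_0+(1+\theta)s$, at the leftmost position proposed so far.

\item[(C3)] Keep a copy until time $t+\theta s$ at each of the positions $x-b+is$, $i=0,1,\dots$, that is smaller than $x-s$.
\end{itemize}

All new positions lie on the delivery path of (C1). In particular, a cluster replaces its copy by one further left at no cost.

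\subsection{Analysis of $\Cluster$}

\begin{observation}\label{obs:near}
Let $(z,t)$ be a point of a base and let $s$ be a scale. Throughout the time interval $[t,t+\theta s]$, a copy is kept at a position in $[z-3s,z]$.
\end{observation}
\begin{proof}
Let $p=(x,t)$ be the request of this base. If $x\le s$, use the time axis. If $z<x-s$, use a copy from (C3). Otherwise $z\ge x-\min\{b,s\}$. Let $(c,t_0)$ be the center of the $s$-cluster of $p$. From now on its copy is at a position between $c-2s\ge x-3s$ and $z$. It is kept long enough, since $t\le t_0+s$.
\end{proof}

Call a request {\em long} if $D\ge4s_K$.

\begin{lem}\label{lem:disjoint}
The boxes of long requests are pairwise disjoint. Hence the sum of $b$ over the long requests is at most $\opt$.
\end{lem}
\begin{proof}
Suppose that the box of a long request $p=(x,t)$ meets the box of an earlier request $q$. The time of $q$ is at most $t$, so the box of $p$ contains a point $(z,t')$ of the base of $q$. Let $s$ be the largest scale with $s\le D/4$. Since $D/4<s_0$, we have $\delta s>D/4$, that is, $\theta s>b\ge t-t'$. By Observation~\ref{obs:near}, a copy was available to $p$ at distance at most $b+3s<4s\le D$. This contradicts (C1). The second claim follows from Observation~\ref{obs:box}, since $b\le x$.
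\end{proof}

\begin{theorem}\label{thm:cluster}
Algorithm $\Cluster$ is $1$-efficient.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:disjoint}, the deliveries cost at most $(4\delta/\theta)\opt+4m\eta$. Now fix a scale $s$.

The centers $p$ of the $s$-clusters are more than $s$ apart in $L_\infty$, so the boxes $[p-s\one,p]$ are disjoint. By Observation~\ref{obs:box} there are at most $\opt/s$ clusters. Thus (C2) costs at most $(1+\theta)\opt$.

Step (C3) keeps no copies unless $b>s$, in which case the request is long. It then keeps at most $b/s$ copies, at cost at most $\theta b$. Thus (C3) costs at most $\theta\,\opt$.

The total cost is therefore at most
\[
\big((K+1)(1+2\theta)+4\delta/\theta\big)\opt+4m\eta .
\]
Since $K\le B\ln2/\ln\delta+1$ and $\delta/\theta=B/\ln^2B$, this gives (\ref{eq:efficient}) with $c=1$. A single request causes cost $O(\Lambda)$ at each of the $O(B)$ scales, which gives the bound $O(mB\Lambda)$.
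\end{proof}

\section{Algorithm $\Guide$, for every dimension}\label{sec:guide}

When there are two or more space coordinates, deliveries alone can be expensive. Algorithm $\Guide$ uses a quadtree together with shortcuts. Once two requests suggest the local direction of $T$, it builds a path in that direction. Where $T$ is nearly straight, this path replaces about $\frac12\log_2B$ levels of the quadtree.

Choose powers of two $\eps=\Theta(1/\ln^2B)$ and $\delta=\Theta(\sqrt B/\ln^{d+10}B)$. By the choice of $B_0$, we may assume that $\eps$ is smaller than any constant required below and that $\delta\ge\eps^{-5}$. Put
\[
w_k=\eps^2\Lambda\,\delta^{-k}\quad(k\ge0),\qquad R_k=w_{k-1}/\eps\quad(k\ge1),
\]
and let $K$ be the least index with $w_K\le\eta$. The {\em levels} are $1,\dots,K$. When the level $k$ is clear we write $w$ and $R$.

The description below allows negative positions. What is actually drawn is the image under $z\mapsto z^+$. This map preserves the order, fixes the requests and does not increase lengths. It sends every point of position $\le0$ to the time axis.

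\paragraph*{Slabs and groups.}
The {\em depth} $\varphi(z)$ of a point is the sum of all its coordinates. Depth is arc length along every path from the origin in $T$. A {\em slab} of level $k$ is a depth interval $I=[iR,(i+1)R)$, and $\bar I$ is its closure. Slabs of successive levels are nested. At each level, a request joins a {\em group} of its own slab whose center is within distance $4R$. If there is none, it becomes the center and first member of a new group.

A {\em rising line} is an affine map $\ell:\R\to\R^d$ with $\varphi(\ell(u))=u$ and $\ell'\ge0$. In particular $\|\ell'\|=1$.

\paragraph*{Guides.}
Consider a group with slab $I$ and center $c$. Its {\em guide} is built when the first member $q$ with $\|q-c\|\ge\eps R$ arrives. Let $t$ be the time of $q$, and define the rising line
\[
g(u)=q+(u-\varphi(q))\,\frac{|q-c|}{\|q-c\|},\qquad g(u)=(g_x(u),g_t(u)).
\]
Let $u_j=\min I+jw$. For $0\le j<R/w$, {\em step} $j$ has
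\[
\text{position }\ y_j=g_x(u_j)-2w\one\quad\text{and time range }\ [\,g_t(u_j)-\eps w,\ g_t(u_{j+1})+\eps w\,].
\]
The guide keeps a copy at $y_j$ during the part of this range that is not before $t$.

Let $j_0$ be the first step whose range ends at or after $t$. Its range contains $t$, because $g_t(\varphi(q))=t$ and $g_t$ is nondecreasing. The point $(y_{j_0},t)$ is the {\em start} of the guide. It lies within $O(w)$ of $g(\bar I)$, and it receives its copy in (G2) below. For $j\ge j_0$, step $j+1$ receives its copy from step $j$ at time $\max\{t,g_t(u_{j+1})-\eps w\}$, which belongs to both ranges. Since $\|g'\|=1$, the steps and the deliveries between them cost at most $(1+2\eps)R$.

The guide {\em reaches} a point $z$ if $z$ is within distance $\eps w$ of $g(\bar I)$.

\paragraph*{Posts.}
The {\em post} of an $s$-cell is a copy at the lowest position of the cell. It is kept from the moment it is built until the time interval of the cell ends. Let $z$ be a point whose time is the current time, and let $s\in[w_K,w_0]$ be a power of two. Procedure $\Fetch(z,s)$ does nothing if the $s$-cell of $z$ already has its post. Otherwise it builds the post by a delivery from the following source.
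\begin{itemize}
\item[(F1)] If $s=w_0$, the source is the supply point. We call this a {\em top} post.
\item[(F2)] If $s=w_k$ for a level $k$, and the level $k$ group of the current request has a guide that reaches $z$, the source is that guide.
\item[(F3)] Otherwise, call $\Fetch(z,2s)$. The source is the post of the $2s$-cell of $z$.
\end{itemize}

On a request $p$, Algorithm $\Guide$ acts as follows.
\begin{itemize}
\item[(G1)] Assign $p$ to a group at every level.
\item[(G2)] For $k=1,\dots,K$ in this order: if $p$ triggers the guide of its level $k$ group, compute the start $z$ of the guide, call $\Fetch(z,w_{k-1})$, deliver from the resulting post to $z$, and build the guide.
\item[(G3)] Call $\Fetch(p,w_K)$ and deliver from the resulting post to $p$.
\end{itemize}

\begin{observation}\label{obs:defined}
All deliveries are legal. A top post costs $O(\Lambda)$, and any other post of scale $s$ costs $O(s)$.
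\end{observation}
\begin{proof}
The start of a level $k$ guide is within $O(R_k)$ of the current request. So in (F1) the post is within $O(R_1)=O(\eps\Lambda)$ of the request, and (\ref{eq:supply}) applies. In (F2), let $z=(y,t)$ be within $\eps w$ of $g(u)$, where $u\in[u_j,u_{j+1}]$. Then $t$ lies in the range of step $j$, and $y_j\le y-w\one$. Hence $y_j$ is at most the lowest position of the $w$-cell of $z$, and is within $O(w)$ of it. Case (F3) is immediate.
\end{proof}

\subsection{Analysis of $\Guide$}

To a group $G$ of level $k$ we {\em charge} two costs. The first is its guide, including the delivery to the start and the post used for that delivery, unless it is a top post. This is at most $(1+O(\eps))R$. The second is the cost of the non-top posts of scales in $(w_k,w_{k-1}]$ that are built by recursive calls while members of $G$ are handled. Such a post is built only after a call $\Fetch(z,w_k)$ has entered case (F3). What remains uncharged is the top posts and $O(\eta)$ per request in (G3).

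We show that there are essentially at most $\opt/R$ groups per level, that a {\em flat} group is charged $(1+o(1))R$, and that the other groups are cheap in total.

\begin{observation}\label{obs:groups}
Each level has at most one group in the slab $[0,R)$, and at most $\opt/R$ other groups.
\end{observation}
\begin{proof}
Requests of depth less than $R$ are within $2R$ of each other. To a center in the slab $[iR,(i+1)R)$, $i\ge1$, assign the part of its path in $T$ with depths in $[(i-1)R,iR)$. This part has length $R$ and lies within $2R$ of the center. Centers in the same slab are more than $4R$ apart, so all these parts are disjoint.
\end{proof}

\subsubsection{Flat groups}

Put $\alpha=\alpha_k=\eps^3w_k$. For a group $G$, let $G^+$ be the set of all requests of the input that lie in the slab of $G$ and within $5R$ of its center. Say that a request $q$ {\em fits} a rising line $\ell$ if $\|q-\ell(\varphi(q))\|\le\alpha$. The group is {\em flat} if all of $G^+$ fits one rising line.

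\begin{lem}\label{lem:flat}
A flat group is charged at most $(1+O(\eps\log\delta))R$.
\end{lem}
\begin{proof}
Let $G$ have level $k$ and slab $I$, and let $G^+$ fit $\ell$. Consider a guide of any level $k'$ that is defined by two requests $c,q\in G^+$, and let $g$ be its line. We have $\|q-c-a\ell'\|\le2\alpha$ for $a=\varphi(q)-\varphi(c)$. Since $\ell'\ge0$ and $\|\ell'\|=1$, the vector $|q-c|$ is within $2\alpha$ of $|a|\ell'$, and hence within $4\alpha$ of $\|q-c\|\ell'$. Thus $\|g'-\ell'\|\le4\alpha/(\eps R_{k'})$. For $u$ in the closed slab of that guide, it follows that
\begin{equation}\label{eq:line}
\|g(u)-\ell(u)\|\le\alpha+4\alpha/\eps\le5\eps^2w .
\end{equation}

We claim that whenever $\Fetch(z,w_k)$ is called while a member $p$ of $G$ is handled, $z$ is within $6\eps^2w$ of $\ell(\bar I)$. There are two cases.
\begin{itemize}
\item $z$ is $p$, or the start of a guide of level at least $k+2$. Then $\|z-p\|=O(R_{k+2})=O(w/(\eps\delta))$, and $p$ fits $\ell$.
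\item $z$ is the start of a guide of level $k+1$. This guide is defined by $p$ and by a center that lies in $I$ and within $4R_{k+1}\le R$ of $p$. Both belong to $G^+$, so (\ref{eq:line}) applies. Moreover $z$ is within $O(w/\delta)$ of the point $g(u)$ of that guide, for some $u$ in its closed slab.
\end{itemize}

By the claim and by (\ref{eq:line}) for the guide of $G$ itself, that guide reaches every such $z$, since $11\eps^2\le\eps$. So posts are charged for recursive calls only while $G$ has no guide. During that period $p$ is within $\eps R$ of the center, and $\|z-p\|=O(R_{k+1})=O(\eps R)$. Hence all these points $z$ lie within $w$ of one piece of $\ell$ of length $O(\eps R)$. For each scale $s\in(w,\eps R]$ they lie in $O(\eps R/s)$ cells, whose posts cost $O(\eps R)$. There are $\log_2\delta$ such scales.
\end{proof}

\subsubsection{The other groups}

A group can fail to be flat because $T$ has two branches nearby, or because a branch bends. We bound the two effects separately.

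Let $X_u$ be the set of points of $T$ of depth $u$, so that $\int|X_u|\,du=\opt$. A request $q$ is {\em crowded} at level $k$ if some point of $X_{\varphi(q)}$, its {\em witness}, is at a distance in $(\alpha/2,12R]$ from $q$. A set is {\em $r$-separated} if its pairwise distances exceed $r$. Let $Z_k$ be a maximal $\alpha$-separated set of requests that are crowded at level $k$.

\begin{lem}\label{lem:crowded}
$\sum_k R_k|Z_k|=O(\delta\eps^{-4})\opt$.
\end{lem}
\begin{proof}
Let $n_r(u)$ be the maximum size of an $r$-separated subset of $X_u$, and let $f(r)=\int n_r(u)\,du$. The function $f$ is nonincreasing and takes values in $[0,\opt]$.

Fix a level and a depth $u$. Let $Z(u)$ consist of those $q\in Z_k$ with $\varphi(q)-\alpha/16\le u\le\varphi(q)$. A crowded request has depth at least $\alpha/4$, so $\int_0^\infty|Z(u)|\,du=|Z_k|\alpha/16$. For $q\in Z(u)$, let $\hat q$ and $\check q$ be the ancestors at depth $u$ of $q$ and of its witness. The points $\hat q$ are $7\alpha/8$-separated, and $3\alpha/8<\|\hat q-\check q\|\le13R$.

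Let $Y\subseteq X_u$ be $30R$-separated of maximum size. Call $q$ {\em near} if $\hat q$ is within $\alpha/8$ of a point $y(q)\in Y$, and {\em far} otherwise. Adding to $Y$ the points $\hat q$ of all far requests gives an $\alpha/8$-separated set. For near requests, the points $y(q)$ are distinct and $\alpha/4<\|\check q-y(q)\|\le14R$. So adding to $Y$ the points $\check q$ of all near requests also gives an $\alpha/8$-separated set. Therefore $n_{\alpha/8}(u)\ge n_{30R}(u)+|Z(u)|/2$. Integration gives
\[
\alpha_k|Z_k|/32\le f(\alpha_k/8)-f(30R_k).
\]
Since $30R_{k+2}\le\alpha_k/8$, the sum of the right-hand sides is at most $\opt$ over the even levels, and likewise over the odd levels. Finally, $R_k/\alpha_k=\delta\eps^{-4}$.
\end{proof}

Next we use the standard long-path decomposition of $T$. At each vertex that is not a leaf, prefer one outgoing edge that leads to a deepest leaf below it. Following preferred edges partitions the edges of $T$ into paths. From any point of $T$, one of these paths continues to a deepest descendant of that point.

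Parametrize each path $P$ of the partition by depth. Extend it to all of $\R$ by giving it the derivative $e_1$ outside its range. The {\em chord} of $P$ on a slab $I$ is the rising line that agrees with $P$ at both ends of $I$. The pair $(P,I)$ is {\em bent} if $\|P(u)-\ell(u)\|>\alpha/2$ for some $u\in I$, where $\ell$ is the chord.

\begin{lem}\label{lem:bent}
The sum of $|I|$ over the bent pairs $(P,I)$ of all levels is $O(\delta^2\eps^{-8})\opt$.
\end{lem}
\begin{proof}
Fix $P$ and let $h=P'-e_1$, so that $\int\|h\|_2^2\le2\len(P)$. Let $h_k$ be obtained by averaging $h$ over each interval $[iR_k,(i+1)R_k)$. These intervals are nested, so the differences $h_{k+1}-h_k$ are orthogonal. Hence
\begin{equation}\label{eq:energy}
\sum_k\int\|h_{k+2}-h_k\|_2^2\le4\len(P).
\end{equation}
Let $(P,I)$ be bent at level $k$, with chord $\ell$. The function $P-\ell$ is $2$-Lipschitz and $R_{k+2}\le\alpha/8$. So $\|P(u)-\ell(u)\|>\alpha/4$ for some multiple $u\in\bar I$ of $R_{k+2}$. At such a point,
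\[
P(u)-\ell(u)=\int_{\min I}^u(h_{k+2}-h_k).
\]
By Cauchy--Schwarz, $\alpha^2/16\le dR\int_I\|h_{k+2}-h_k\|_2^2$. Equivalently, $R\le16d\,\delta^2\eps^{-8}\int_I\|h_{k+2}-h_k\|_2^2$. Sum over the bent pairs and use (\ref{eq:energy}).
\end{proof}

\begin{lem}\label{lem:nonflat}
The groups that are not flat are charged $O(\delta^2\eps^{-d-9})\opt$ in total, over all levels.
\end{lem}
\begin{proof}
Let $G$ be a group of level $k$ with slab $I$. Let $q^*$ be a deepest request of $G^+$, and let $a$ be its ancestor at depth $\min I$. The {\em spine} of $G$ is a path $P$ of the partition that continues from $a$ to a deepest descendant of $a$. For every $q\in G^+$, the point $P(\varphi(q))$ belongs to $T$. Its distance from $q$ is at most
\[
\|q-q^*\|+\|q^*-a\|+\|a-P(\varphi(q))\|\le12R .
\]
Thus every $q\in G^+$ is either crowded or within $\alpha/2$ of $P(\varphi(q))$.

Let $\zeta(G)$ be the number of points of $Z_k$ within $6R$ of the center of $G$. If $\zeta(G)=0$, then no request of $G^+$ is crowded. If in addition $(P,I)$ is not bent, then $G^+$ fits the chord. So a group that is not flat has $\zeta(G)\ge1$ or a bent pair $(P,I)$.

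Centers in a slab are $4R$-separated. Hence each point of $Z_k$ contributes to $\zeta(G)$ for $O(1)$ groups. Likewise each pair $(P,I)$ arises from $O(1)$ groups, since their centers are within $6R$ of $P(\min I)$. Lemmas~\ref{lem:crowded} and~\ref{lem:bent} now give
\begin{equation}\label{eq:nonflat}
\sum_{G\text{ not flat}}R\,(1+\zeta(G))=O(\delta^2\eps^{-8})\opt .
\end{equation}

It remains to bound the charge of $G$. Every member lies within $\alpha$ of $P(I)$ or of one of the $\zeta(G)$ points. So for $s\in(w,\eps R]$, the members occupy $O(R/s+\zeta(G))$ of the $s$-cells. The argument of a call $\Fetch(z,w_k)$ is within $O(R_{k+1})=O(w/\eps)$ of the current request. This multiplies the number of cells by $O(\eps^{-d})$. Summing over $s$, we find that $G$ is charged $O(\eps^{-d}R(\log\delta+\zeta(G)))$. Apply (\ref{eq:nonflat}) and $\log\delta=O(1/\eps)$.
\end{proof}

\begin{theorem}\label{thm:guide}
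Algorithm $\Guide$ is $2$-efficient in every dimension.
\end{theorem}
\begin{proof}
We first deal with very large scales. A level $k$ guide is built only if $\eps R_k\le2\opt$. Hence, for a suitable constant $C$, every argument $z$ of $\Fetch$ has $\|z\|\le C\opt/\eps$. A post of a larger scale has position $\le0$. It is drawn on the time axis, as is its source, and costs nothing.

Consequently, a level with $w_k>C\opt/\eps$ is charged nothing. Over the other levels, flat groups in the first slab are charged $O(\sum R_k)=O(\delta\eps^{-2})\opt$. Similarly, top posts are free unless $w_0\le C\opt/\eps$. In that case there are $O(\eps^{-d}(\opt/w_0+1))$ of them by Observation~\ref{obs:box}, and they cost $O(\eps^{-d-3})\opt$.

By Observation~\ref{obs:groups} and Lemmas~\ref{lem:flat} and~\ref{lem:nonflat}, the total cost is at most
\[
\big(K(1+O(\eps\log\delta))+O(\delta^2\eps^{-d-9})\big)\opt+O(m\eta).
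\]
Here $\eps\log\delta=O(1/\ln B)$ and $\delta^2\eps^{-d-9}=O(B/\ln^2B)$. Also $K\le B\ln2/\ln\delta+1$, where $\ln\delta=\frac12\ln B-O(\ln\ln B)$. This gives (\ref{eq:efficient}) with $c=2$. A single request causes at most $K$ guides and $K+1$ chains of calls, each of cost $O(\Lambda)$. This gives the bound $O(mB\Lambda)$.
\end{proof}

\section{Optimal algorithms for $\RSA$ and for $\DMCD$}\label{sec:chain}

Restarting an algorithm whenever a guess of $N$ fails would lose a constant factor. Instead, we maintain a chain of bands, and change it only at its ends. The band algorithm is $\Cluster$ if $d=2$ and $\Guide$ otherwise, so it is $c_d$-efficient.

\subsection{Blocks}

For a power of two $s$, the {\em $s$-anchor} of $p=(x,t)$ is the point $\big((s\lfloor x/s\rfloor-s\one)^+,\,t\big)$. A {\em block} $(\eta,\Lambda)$, of {\em length} $B=\log_2(\Lambda/\eta)$, receives requests whose $\Lambda$-anchors hold copies. It provides copies at their $\eta$-anchors, as follows.

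If the block has already handled a request in the $\eta$-cell of $p$, it does nothing. Otherwise it passes $p'=((x-2\eta\one)^+,t)$ to its own instance of the band algorithm. The $\Lambda$-anchor of $p$ serves as the supply point, and satisfies (\ref{eq:supply}) for $p'$. The block then delivers from $p'$ to the $\eta$-anchor of $p$, and keeps that copy for $\eta$ time units. This covers all later requests in the cell.

\begin{observation}\label{obs:block}
A block that handles $m$ requests costs $O(mB\Lambda)$. If $\eta\le\opt$, it also costs at most
\[
\Big(c_d+O\Big(\frac{\ln\ln B}{\ln B}\Big)\Big)\frac{B\ln2}{\ln B}\cdot\opt .
\]
\end{observation}
\begin{proof}
The map $p\mapsto p'$ takes $T$ to a solution for the passed requests and does not increase length. By Observation~\ref{obs:box}, $O(\opt/\eta)$ requests are passed when $\eta\le\opt$. Each of them adds $O(\eta)$ to the cost. Now apply the two bounds in the definition of efficiency.
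\end{proof}

\subsection{Algorithm $\Chain$}

Fix a nondecreasing sequence of integers $B_j\ge B_0$ with $B_j=\Theta(\ln j/(\ln\ln j)^2)$ as $j\to\infty$. Let $M_j$ be the largest space coordinate among the first $j$ requests, and let $M=M_N\le\opt$. While $M_j=0$, the time axis serves all requests. Afterwards the algorithm maintains powers of two $\sigma_0>\dots>\sigma_r$ and a block $(\sigma_{i+1},\sigma_i)$ for each $i<r$. It handles request $j$ as follows.
\begin{itemize}
\item[(H1)] Discard the blocks with $\Lambda\le M_j/j^3$. If no block remains, let the sequence consist only of the least power of two that exceeds $M_j$.
\item[(H2)] Add new blocks of length $B_j$ at the top until $\sigma_0>M_j$, and at the bottom until $\sigma_r\le M_j/j^3$.
\item[(H3)] The $\sigma_0$-anchor of the request is on the time axis. Pass the request through the blocks from top to bottom, and deliver to it from its $\sigma_r$-anchor.
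\end{itemize}
After step $j$, every block has $\Lambda>M_j/j^3$ and $\eta\le M_j$. Hence the total length of the chain is at most $3\log_2j+2B_j$.

\begin{theorem}\label{thm:upper}
Algorithm $\Chain$ is $(c_d+O(\gamma(N)))\lambda(N)$-competitive for $\RSA$ in $\R^d$.
\end{theorem}
\begin{proof}
The final deliveries in (H3) cost $O(\sum_jM/j^3)=O(M)$. The blocks discarded at step $j$ have handled fewer than $j$ requests, and their values of $\Lambda$ are distinct powers of two. They cost $O(jB_jM/j^3)$, which sums over $j$ to $O(M)$. In the same way, the blocks of the final chain with $\Lambda\le M/N$ cost $O(B_NM)$.

The remaining blocks have total length at most $\log_2N+2B_N$. Put $N'=\lfloor\exp(\ln N/(\ln\ln N)^2)\rfloor$, and split them in two.

Those created by step $N'$ all belonged to the chain after that step, so their total length is $O(\log N')$. By Observation~\ref{obs:block}, they cost $O(\log N')\opt$.

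Each of the others has length $B\ge B_{N'}$, so $\ln B\ge\ln\ln N-O(\ln\ln\ln N)$. By Observation~\ref{obs:block}, together they cost at most
\[
(c_d+O(\gamma(N)))\,\frac{(\log_2N+2B_N)\ln2}{\ln\ln N}\,\opt .
\]
Both $B_N$ and $\log N'$ are $O(\lambda(N)/\ln\ln N)$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:unordered}
Unordered $\RSA$ in $\R^d$ has a deterministic $(2+O(\gamma(N)))\lambda(N)$-competitive algorithm.
\end{corollary}
\begin{proof}
Give every request the time $0$ and run $\Chain$ in $\R^{d+1}$.
\end{proof}

\subsection{The directed line}

\begin{theorem}\label{thm:dmcd}
$\DMCD$ has a deterministic $(1+O(\gamma(\nu)))\lambda(\nu)$-competitive algorithm, where $\nu=\min\{n,N\}$.
\end{theorem}
\begin{proof}
Ignore repeated requests and requests at node $0$, so that $N\le\opt$. Simulate planar $\Chain$, using $\min\{j,n\}$ in place of $j$ both in $B_j$ and in $j^3$. For $N\le n$ nothing changes.

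Suppose that $N>n$. The final deliveries cost $O(M+N)$. The blocks with $\Lambda\le1$ cost $O(B_n)$ per request, and so $O(B_n)\opt$ in total. A block with $\Lambda>1$ can be discarded only before step $n$, and all such blocks cost $O(M)$ as before. The remaining blocks have total length at most $\log_2n+2B_n$. The rest of the proof of Theorem~\ref{thm:upper} applies with $n$ in place of $N$.

To obtain a solution on the grid, round every position up. Store a copy from time $t$ to time $t+1$ only if the simulation keeps it throughout $[t,t+1]$. This is feasible and online, because the simulation delivers only at request times, which are integers. Storage costs do not increase, and each delivery grows by at most $1$.

A request causes at most two deliveries per block, and one more in (H3). Define $\nu'$ from $\nu$ as $N'$ was defined from $N$. At any step, the chain has $O(\log\nu')$ blocks created by step $\nu'$, and $O(\log\nu/B_{\nu'})$ others. So rounding adds $O(\lambda(\nu)/\ln\ln\nu)\opt$.
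\end{proof}

\section{Lower bounds}\label{sec:lower}

Each proof gives a distribution on inputs, independent of the algorithm, for which the expected cost of any algorithm is at least $\rho\,\E[\opt]$. Some fixed input then has ratio at least $\rho$.

\subsection{The plane and the directed line}

\begin{theorem}\label{thm:lower1}
Every randomized algorithm for planar $\RSA$ has ratio at least $(1-O(\gamma(N)))\lambda(N)$. The same holds for $\DMCD$, with $\nu$ in place of $N$.
\end{theorem}
\begin{proof}
For a large integer $K$, put $h=\lceil\ln K\rceil$, $\delta=Kh^2+1$ and $L=h\delta^K$. In round $i=1,\dots,L$, first request $(i,hi)$. If $i>\delta^K$, then for each $k=0,\dots,K-1$ independently, issue the {\em side request} $(i-\delta^k,hi)$ with probability $1/(Kh\delta^k)$.

A staircase of length $L(h+1)$ serves the points $(i,hi)$. A side request can be attached to it by a vertical segment of length $h\delta^k$. Hence $\E[\opt]\le L(h+2)$.

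For $i>\delta^K$ and $0\le k<K$, consider the pairwise disjoint rectangles
\[
W_{i,k}=(i-\delta^{k+1},\,i-\delta^k]\times(h(i-1),\,hi].
\]
Once $(i,hi)$ has been served, no vertical length can be added in $W_{i,k}$. Condition on the execution up to that moment. Suppose that the vertical length in $W_{i,k}$ is less than $h$. If the side request $(i-\delta^k,hi)$ is issued, its path must then enter $W_{i,k}$ from the left, and so has horizontal length $(\delta-1)\delta^k$ there. The expected length in $W_{i,k}$ is therefore at least $(\delta-1)/(Kh)=h$. The same bound is trivial if the vertical length is at least $h$.

So the expected cost is at least $(L-\delta^K)Kh=LK(h-1)$, and the ratio is at least $K(h-1)/(h+2)$. There are at most $L(K+1)$ requests, and $\ln(L(K+1))=K(\ln K+O(\ln\ln K))$. The largest $K$ with $L(K+1)\le N$ is thus $(1-O(\gamma(N)))\lambda(N)$.

The requests and the offline solution lie on the integer grid, at nodes $0,\dots,L$. For $\DMCD$, choose the largest $K$ with $L(K+1)\le\nu$.
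\end{proof}

\subsection{Unordered requests and higher dimensions}

\begin{theorem}\label{thm:lower2}
Every randomized algorithm for unordered $\RSA$ with $d\ge2$, or for online $\RSA$ with $d\ge3$, has ratio at least $(2-O(\gamma(N)))\lambda(N)$.
\end{theorem}
\begin{proof}
It suffices to treat unordered $\RSA$ in the plane. In the other cases, set all further coordinates, including time, to zero, and project the solution onto the first two coordinates.

Use the coordinates $u=x_1+x_2$ and $y=x_1-x_2$. Along a monotone path, $u$ is arc length and $y$ is a $1$-Lipschitz function of $u$. For a large integer $K$, put $\theta=1/\ln K$ and $\beta=\sqrt{\theta/K}$. Let $\delta$ be the least even integer with $\delta\ge2/(\beta\theta^2)$. The {\em $k$-intervals} partition $[0,1]$ into pieces of length $r_k=\delta^{-k}$.

\paragraph*{The input.}
We construct $1$-Lipschitz functions $f_0=0,f_1,\dots,f_K$, with $f_k$ affine on every $k$-interval. A $(k-1)$-interval $I$ is {\em open} if the slope of $f_{k-1}$ on it has absolute value at most $1-\beta$. On an open interval put
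\[
f_k(u)=f_{k-1}(u)+\beta\,\xi_I\dist(u,\partial I),
\]
where the $\xi_I$ are independent and uniform in $[-1,1]$. Elsewhere put $f_k=f_{k-1}$. Stage $k=1,\dots,K$ requests the points $(u,f_k(u))$ for all multiples $u\in(0,1]$ of $r_k$. There are at most $2\delta^K$ requests. All of them lie on the graph of $f_K$, so one staircase serves them and $\opt\le1$.

\paragraph*{Each stage needs length close to $1$.}
Let $U_k$ be the union of those $k$-intervals whose parent $I$ is open and which are at distance at least $\theta r_{k-1}$ from $\partial I$. This set is determined before stage $k$. For almost every $u$, the slopes $f_k'(u)$ form a martingale with increments at most $\beta$. By Chebyshev's inequality, a given interval fails to be open with probability at most $K\beta^2/(1-\beta)^2\le2\theta$. Hence
\[
\E|U_k|\ge(1-2\theta)(1-2\theta-2/\delta)\ge1-5\theta .
\]

Call a point $(u,y)$ {\em close} at stage $k$ if $|y-f_k(u)|\le2r_k$. Let $S_k$ be the set of such points with $u\in U_k$, and let $F_k$ be the solution after stage $k$. Over any $k$-interval, the path to the request at its right end consists of close points. Therefore
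\begin{equation}\label{eq:stage}
\E\len(F_k\cap S_k)\ge\E|U_k|\ge1-5\theta .
\end{equation}

\paragraph*{Length is rarely reused.}
Since $|f_k-f_{k-1}|\le r_{k-1}/2$, a point that is close at some stage is close at all earlier stages. Given the history before stage $k$, and given $u\in U_k$, the value $f_k(u)$ is uniform on an interval of length at least $2\beta\theta r_{k-1}$. So $(u,y)$ is close at stage $k$ with conditional probability at most $2/(\beta\theta\delta)\le\theta$.

Consider a point $(u,y)$ drawn in stage $j$, and let $k_1<k_2<\cdots$ be the later stages with $u\in U_k$. To lie in $S_{k_i}$, the point must be close at each of the stages $k_1,\dots,k_i$. Given the history through stage $j$, this has probability at most $\theta^i$. So the expected number of stages $k\ge j$ with $(u,y)\in S_k$ is at most $1/(1-\theta)$. Integrating over the points drawn in each stage, and using (\ref{eq:stage}), we get
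\[
K(1-5\theta)\le\sum_k\E\len(F_k\cap S_k)\le\frac{\E\len(F_K)}{1-\theta}.
\]
The ratio is thus at least $K(1-6\theta)$. Since $\ln\delta=\frac12\ln K+O(\ln\ln K)$, the largest $K$ with $2\delta^K\le N$ is $(2-O(\gamma(N)))\lambda(N)$.
\end{proof}

Theorems~\ref{thm:upper}, \ref{thm:dmcd}, \ref{thm:lower1} and~\ref{thm:lower2}, together with Corollary~\ref{cor:unordered}, prove Theorem~\ref{thm:main}.

\section{Undirected Euclidean Steiner trees}\label{sec:undirected}

In this section, points of $\R^d$ arrive in any order, the algorithm must keep them connected using arbitrary segments, and lengths are Euclidean. We do not determine the leading constant here.

For a set $\Gamma$ and a dyadic cube $Q$ of side $R_Q$, let $3Q$ be the concentric cube of side $3R_Q$, and put
\[
\beta_\Gamma(Q)=R_Q^{-1}\inf_{\text{lines }\ell}\ \sup_{z\in\Gamma\cap3Q}\dist(z,\ell),
\]
with value $0$ if $\Gamma$ misses $3Q$. Jones \cite{Jones} for $d=2$, and Okikiolu \cite{Oki} for general $d$, proved that every connected set $\Gamma\subset\R^d$ of finite length satisfies
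\begin{equation}\label{eq:jones}
\sum_{Q\text{ dyadic}}\beta_\Gamma(Q)^2R_Q=O(\len(\Gamma)).
\end{equation}

\begin{theorem}\label{thm:undirected}
For every fixed $d\ge2$, the online Steiner tree problem in Euclidean $\R^d$ has a deterministic $O(\frac{\log N}{\log\log N})$-competitive algorithm. By \cite{AA}, this order is optimal.
\end{theorem}
\begin{proof}
Take the first point as the origin. Let $M_j$ be the largest norm among the first $j$ points, and let $M=M_N\le\opt$. Assume for now that an upper bound $\hat N$ on $N$ is known. Let $\delta\ge2$ be a power of two of order $(\log\hat N)^{1/(d+3)}$.

If $M_j>0$, point $j$ uses the powers of $\delta$ from the smallest one above $M_j$ down to the largest one that is at most $M_j/\hat N$. Consider its cells at these scales. We join the origin to the lowest corner of the largest cell, join the lowest corners of consecutive cells, and join the last corner to the point. Connections already made are not repeated. The first and last of these connections cost $O(\delta M)$ in total.

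Corners are joined inside an $R$-cell $Q$ as follows. The first subcell corner $c$ to be needed is joined directly to the corner of $Q$. We keep a radius $\rho$, initially $0$. When a new subcell corner $q$ is needed and $\|q-c\|_2>2\rho$, we set $\rho=\|q-c\|_2$ and draw the segment through $q$ with midpoint $c$ and length $4\rho$. Otherwise we join $q$ to the nearest point of the last segment so drawn. The radii at least double, so these segments have total length $O(R)$. Each corner costs $O(R)$, and so $Q$ costs $O(\delta^dR)$.

Let $\Gamma$ be an optimal tree, and suppose that $\beta_\Gamma(Q)\le1/\delta$. Then all the corners needed in $Q$ lie within $O(R/\delta)$ of one line, so there are $O(\delta)$ of them. Let $q_0$ define the last segment, and let $\|q-c\|_2\le2\|q_0-c\|_2$. As $c$, $q_0$ and $q$ are all within $O(R/\delta)$ of one line, $q$ is within $O(R/\delta)$ of the line through $c$ and $q_0$. Its projection on this line lies on the segment. Hence such a cell costs only $O(R)$.

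The scales below $M/\hat N$ cost $O(R)$ per point and scale, and so $O(M)$ in total. There are $O(\log_\delta\hat N)$ other scales, all at most $\delta M$. As $\Gamma$ is connected, each has $O(\opt/R+1)$ occupied cells. The cells with $\beta_\Gamma(Q)\le1/\delta$ thus cost $O(\log_\delta\hat N+\delta)\opt$. By (\ref{eq:jones}), the other cells cost $O(\delta^{d+2})\opt$. The total is $O(\frac{\log\hat N}{\log\log\hat N})\opt$.

If $N$ is unknown, start with a constant $\hat N$. Whenever it is exceeded, square it and restart with the same origin. The optimum of each phase is at most $\opt$, and the bounds for the phases grow geometrically.
\end{proof}

\end{document}
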